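\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\KL}{KL}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{A square-root upper bound and a dimension-free lower bound for the centerflat depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\delta(d,k)$ be the largest number such that every Borel probability measure in $\mathbb R^d$ has a $k$-flat of half-space depth at least $\delta(d,k)$. For fixed $k$ and large $d$, the Rado bound and its improvement by Magazinov and P\'or give $d\cdot\delta(d,k)\ge 1-o(1)$. Bukh, Matou\v{s}ek and Nivasch conjectured that $d\cdot\delta(d,k)\ge k+1-o(1)$.

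We show that neither bound has the right order in $k$. For $k\ge3$ and $d\ge e^k$ we prove
$$c\left(\frac{\log k}{\log\log k}\right)^{1/3}\le d\cdot\delta(d,k)\le C\sqrt k\,\log^4k,$$
where $c,C>0$ are absolute constants. So the conjecture overestimates the depth by a factor of at least $k^{1/2-o(1)}$, while the Rado bound can be beaten by a factor that grows with $k$ and does not depend on $d$.
\end{abstract}

\section{Introduction}

Consider a Borel probability measure $\mu$ in $\mathbb R^d$ and a $k$-flat $\alpha$, where $0\le k<d$. The {\it depth} of $\alpha$, written $\depth_\mu(\alpha)$, is the infimum of $\mu(H)$ over the closed half-spaces $H\supset\alpha$. We study the depth that can always be guaranteed:
$$\delta(d,k)=\inf_\mu\,\sup_\alpha\,\depth_\mu(\alpha).$$
For points the answer is classical.

\begin{thm*}[Rado,~\cite{rad}]
$\delta(d,0)=\tfrac1{d+1}$.
\end{thm*}

The following extension to flats was proposed in~\cite{bmn}.

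\begin{conj*}[Bukh, Matou\v{s}ek, Nivasch]
For all $0\le k<d$ one has $\delta(d,k)\ge\tfrac{k+1}{k+d+1}$.
\end{conj*}

It holds for $k=0$, for $k=d-1$, and, by~\cite{bmn}, for $k=d-2$. Bukh and Nivasch~\cite{bn} proved the upper bound $\delta(d,1)\le\tfrac2{d+2}$. It follows from work of Klartag~\cite{kla} that $\delta(d,k)\to\tfrac12$ when $d\to\infty$ with $d-k$ fixed.

We are interested in the opposite regime, where $k$ is small compared with $d$. Rado's theorem, applied to a projection of $\mu$, gives the {\it Rado bound} $\delta(d,k)\ge\tfrac1{d-k+1}$. Magazinov and P\'or~\cite{mp} improved it to
$$\delta(d,k)\ge\frac1{d-k+1}+\frac1{3(d-k+1)^3}\qquad(1\le k\le d-2).$$
Blagojevi\'c, Karasev and Magazinov~\cite{bkm} extended this to several measures. For each fixed $k$ these bounds are $(1+o(1))/d$.

In the other direction, the uniform measure on the vertices of a simplex gives
\begin{equation}\label{eq:triv}
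\delta(d,k)\le\frac{k+1}{d+1}.
\end{equation}
Indeed, on any non-empty flat some barycentric coordinate is not identically zero. By induction on $k$, there are at most $k+1$ coordinates with no common zero on $\alpha$. So $\alpha$ can be strictly separated from the face spanned by the other vertices.

Thus the published bounds leave the order of $d\cdot\delta(d,k)$, for large $d$, anywhere between $1$ and $k$, and the conjecture predicts the upper end. We rule out both ends.

\begin{thm}\label{thm:upper}
There is an absolute constant $C$ such that for all $2\le k<d$
$$\delta(d,k)\le\frac Cd\cdot\frac{k\log^4k}{\sqrt{\min(k,\log d)}}.$$
\end{thm}

\begin{thm}\label{thm:lower}
There is an absolute constant $c>0$ such that for all $3\le k<d$
$$\delta(d,k)\ge\frac cd\left(\frac{\log k}{\log\log k}\right)^{1/3}.$$
\end{thm}

\begin{cor}\label{cor:main}
If $k\ge2$ and $d\ge e^k$, then $\delta(d,k)\le C\sqrt k\log^4k/d$. Moreover, there is an absolute constant $C'$ such that the conjecture of Bukh, Matou\v{s}ek and Nivasch fails whenever $k\ge C'$ and $\log d\ge C'\log^8k$.
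\end{cor}

\begin{proof}[Reduction to Theorem~\ref{thm:upper}]
For $d\ge e^k$ the minimum in Theorem~\ref{thm:upper} equals $k$. The conjectured value is at least $\tfrac k{2d}$, which exceeds the bound of Theorem~\ref{thm:upper} once $\min(k,\log d)>4C^2\log^8k$.
\end{proof}

The two theorems do not match, and the exact order of $\delta(d,k)$ remains open. We expect that the exponent $\tfrac12$ in Corollary~\ref{cor:main} is the right one, but we have no proof. The constants are large, so the results give nothing new for small $k$ such as $k=1$.

Sections~2 and~3 state the lemmas. Sections~4 and~5 derive the two theorems from them, and Sections~6--9 prove the lemmas.

\section{Geometric part: statements}

All logarithms are natural. We write $\mathsf H$ for Shannon entropy and $\KL$ for relative entropy. For a coloring $\chi$ of a finite set, $\mathsf H(\chi)$ is the entropy of the color of a uniformly random element.

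\subsection{Caps of a convex body}

The volume of a compact convex set is taken in its affine hull, and a point has volume $1$. The first lemma says that non-negative affine functions which are nearly zero on large parts of a body fall into few classes of nearly equal functions.

\begin{lem}[Cap Lemma]\label{lem:cap}
Let $k\ge5$ and $u\ge4$ be integers, and let $P$ be a non-empty compact convex set of dimension at most $k$. Let $(g_v)_{v\in I}$ be a finite family of affine functions with $0\le g_v\le1$ on $P$. Suppose that all the numbers
$$r(v)=\log\frac{\vol P}{\vol\,(P\cap\{g_v\le k^{-u}\})}$$
are finite, and let $\bar r$ be their mean. Then there is a coloring $\chi$ of $I$ such that
\begin{enumerate}
\item $|g_v-g_w|\le k^{5-u}$ on $P$ whenever $\chi(v)=\chi(w)$;
\item $\mathsf H(\chi)\le u(\bar r+1)$;
\item $\chi$ uses at most $\exp\bigl(u(\max_v r(v)+1)\bigr)$ colors.
\end{enumerate}
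\end{lem}

The size of $I$ plays no role in this statement.

\subsection{Light half-spaces through a center}

The next lemma is the only geometric input for Theorem~\ref{thm:lower}. Its point is that $M$ does not depend on $d$.

\begin{lem}[Removal Lemma]\label{lem:removal}
For an integer $s\ge1$ put $h=2^{10}s^3$ and $M=2^{37}s^{10}$. Let $\lambda$ be an absolutely continuous measure in $\mathbb R^d$ of total mass $N=d+1\ge2^{29}s^9$, and let $\Omega$ be a Borel set with $\lambda(\Omega)\ge N/2$. Then there are a point $c(\Omega)$ and Borel sets $R_1,\ldots,R_M\subseteq\Omega$ such that
\begin{enumerate}
\item $\lambda(R_j)\le N/(2h)$ for every $j$;
\item if a closed half-space $H$ contains $c(\Omega)$ and $\lambda(H)\le s$, then $\lambda(H\cap R_j)\ge2s/h$ for some $j$.
\end{enumerate}
\end{lem}

\section{Combinatorial part: statements}\label{sect:comb}

The measure for Theorem~\ref{thm:upper} comes from a random hypergraph. In Sections~3, 4, 7 and~8 we assume that $k$ is larger than a suitable absolute constant, and that the integers $D,t,n$ and the number $\eta$ satisfy
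\begin{equation}\label{eq:param}
\log^4k\le D\le\sqrt k,\qquad t=3\lceil\log k\rceil,\qquad n\ge e^{6D^2},\qquad\eta=e^{-5}.
\end{equation}

Let $V$ be the disjoint union of $n$-element sets $V_1,\ldots,V_t$, with indices taken modulo $t$. Given bijections $\pi_{i,a}:[n]\to V_a$ for $i\in[D]$ and $a\in[t]$, define $Dn$ {\it edges}
$$\{\pi_{i,1}(x),\ldots,\pi_{i,t}(x)\},\qquad i\in[D],\ x\in[n].$$
Denote the family of edges by $E$. Every vertex lies in exactly $D$ edges. For $v\in V_a$ put $\sigma_i(v)=\pi_{i,a+1}\pi_{i,a}^{-1}(v)$. This is the vertex of $V_{a+1}$ in the $i$th edge at $v$.

For a coloring $\chi$ of $V$, let $\nu_a$ be the distribution of colors on $V_a$. Let $\Sigma_a$ be the distribution of the {\it colored star}
$$\bigl(\chi(v),\chi(\sigma_1(v)),\ldots,\chi(\sigma_D(v))\bigr),$$
where $v$ is uniform in $V_a$.

\begin{lem}\label{lem:random}
The bijections can be chosen so that the following hold.
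\begin{enumerate}
\item[(A)] Every $Y\subseteq V$ with $|Y|\le\eta|V|$ contains at most $\tfrac{3|Y|}{2t}$ edges.
\item[(B)] For every coloring of $V$ with at most $e^{2D}$ colors and every $a$,
$$\mathsf H(\Sigma_a)\ge(D-1)\mathsf H(\nu_{a+1})-1.$$
\end{enumerate}
\end{lem}

Outside the proof of Lemma~\ref{lem:random}, we fix such a hypergraph. For $S\subseteq E$, call a vector $p\in\mathbb R^V$ {\it $S$-avoiding} if $p=\sum_{f\in E\setminus S}\psi_f\mathbf 1_f$ with all $\psi_f\ge0$. Here $\mathbf 1_f$ is the indicator vector of $f$. In that case $\psi_f\le p_w$ for all $w\in f$, and hence
\begin{equation}\label{eq:local}
0\le p_v\le\sum_{f\ni v,\ f\notin S}\ \min_{w\in f}p_w\qquad\text{for every }v\in V.
\end{equation}

Property (A) prevents such vectors from concentrating on few vertices.

\begin{lem}[Spreading Lemma]\label{lem:spread}
Suppose that the coordinates of $p\in\mathbb R^V$ have mean $1$, and that $p$ is $\{f\}$-avoiding for every $f\in E$. Then more than $\eta|V|$ vertices $v$ satisfy $p_v>1/k$.
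\end{lem}

Property (B) is used through the next lemma. Let $\chi$ be a coloring of $V$ in which one color, possibly unused, is called {\it white}. Given $W\subseteq V$, call an edge {\it blocked} if it contains a non-white vertex whose color occurs in $W$. Let $\kappa(v)$ be the least number of non-blocked edges at a vertex having the same color as $v$.

\begin{lem}[Pool Lemma]\label{lem:pool}
Suppose that $\chi$ uses at most $e^{2D}$ colors and that at most $|V|/D$ vertices are white. Then there is a set $W\subseteq V$ with $|W|\le15tD\log k$ for which the mean of $\kappa$ over $V$ is at most $4\mathsf H(\chi)+4$.
\end{lem}

Informally, the lemmas work together as follows. To show that a flat is shallow, we delete few edges so that the flat contains no non-zero avoiding vector. Forcing one coordinate to vanish costs $D$ edges, so doing this $k$ times is too expensive. But once no such deletion shrinks the set of candidate vectors much, the Cap Lemma sorts the coordinates into few classes of nearly equal ones. The Pool Lemma then makes a typical coordinate nearly vanish at a much lower price. We repeat with the new prices until the Spreading Lemma gives a contradiction.

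\section{Deduction of Theorem~\ref{thm:upper} from Lemmas~\ref{lem:cap} and \ref{lem:random}--\ref{lem:pool}}

Put
$$D=\left\lfloor\min\left(\sqrt k,\tfrac13\sqrt{\log d}\right)\right\rfloor,\qquad t=3\lceil\log k\rceil,\qquad n=\left\lfloor\frac{d+1}t\right\rfloor.$$
If $k$ is bounded or $D<\log^4k$, the theorem follows from~\eqref{eq:triv} for a suitable $C$. Otherwise $n\ge d/(2t)\ge d^{2/3}\ge e^{6D^2}$, so~\eqref{eq:param} holds.

Regard $V$ as a subset of the coordinates of $\mathbb R^{d+1}$, and identify $\mathbb R^d$ with the hyperplane on which the coordinates sum to $tn$. Let $\mu$ give mass $1/(Dn)$ to the point $n\mathbf 1_f$ for each $f\in E$. We use the parameters
$$J=\lceil\log k\rceil,\qquad u_j=4+6(J-j),\qquad\varepsilon_j=k^{-u_j}\quad(0\le j\le J),\qquad\Lambda=\frac{52u_0}\eta,$$
$$B_1=\Lambda k\log\frac2{\varepsilon_0},\qquad B_2=15JtD^2\log k,\qquad B=B_1+B_2+D+k+2.$$
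Then $B=O(k\log^3k)$. We will show that every $k$-flat has depth at most
$$\frac B{Dn}=O\left(\frac{k\log^4k}{Dd}\right),$$
which proves the theorem. Suppose, to the contrary, that a $k$-flat $\alpha$ has larger depth.

\medskip\noindent{\bf Step 1. The candidate vectors.}
For $S\subseteq E$ put
$$K(S)=\alpha\cap\conv\{n\mathbf 1_f:f\notin S\},\qquad K^*(S)=\bigcap_{f\in E}K(S\cup\{f\}).$$
If $|S|\le B$, then $K(S)\ne\varnothing$. Otherwise some closed half-space would contain $\alpha$ and miss the convex hull, and its measure would be at most $B/(Dn)$. Helly's theorem in $\alpha$ now gives
\begin{equation}\label{eq:helly}
K^*(S)\ne\varnothing\qquad\text{whenever }|S|\le B-k-1.
\end{equation}
The points of $K^*(S)$ are $S$-avoiding vectors in $\mathbb R^V$ with mean coordinate $1$, and $K^*(S)$ decreases as $S$ grows. Put $P_0=K^*(\varnothing)$. Lemma~\ref{lem:spread} applies to every point of $P_0$.

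By John's theorem~\cite{john}, there is an ellipsoid in $P_0$, with center $z$, whose dilation by the factor $k$ about $z$ contains $P_0$. The coordinate $p_v$ is non-negative on the ellipsoid, so $p_v\le(k+1)z_v$ on $P_0$. Call $v$ {\it white} if $\max_{P_0}p_v>k^3$. The numbers $z_v$ have mean $1$, so the fraction of white vertices is at most
$$\frac{k+1}{k^3}\le\min\left(\frac1D,\frac\eta2\right).$$
Let $I$ be the set of non-white vertices. For $v\in I$ put $g_v(p)=p_v/k^3$, so that $0\le g_v\le1$ on $P_0$.

\medskip\noindent{\bf Step 2. The procedure.}
We maintain a set $S\subseteq E$ and a compact convex set $P$ with $K^*(S)\subseteq P\subseteq P_0$. Initially $S=\varnothing$ and $P=P_0$. There are rounds $j=0,1,\ldots,J$. At the start of round $j$ we define a {\it price} $\kappa_j(v)\le D$ for each $v\in I$, with the following property.
\begin{enumerate}
\item[$(*)$] At any time in round $j$, one can add at most $\kappa_j(v)$ edges to $S$ so that $g_v\le\varepsilon_j/2$ on $K^*(S)$.
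\end{enumerate}
In round $0$ we take $\kappa_0(v)=D$. Adding all the edges at $v$ gives $g_v=0$, by~\eqref{eq:local}. The prices for later rounds are defined in Step~4.

During round $j$ write, for the current $P$,
$$r(v)=\log\frac{\vol P}{\vol\,(P\cap\{g_v\le\varepsilon_j\})}.$$
As long as some $v\in I$ has $r(v)>(\kappa_j(v)+1)/\Lambda$, we make a {\it move} of {\it weight} $\kappa_j(v)+1$: we add the edges given by $(*)$ to $S$ and replace $P$ by $P\cap\{g_v\le\varepsilon_j\}$. The round ends when
\begin{equation}\label{eq:end}
r(v)\le\frac{\kappa_j(v)+1}\Lambda\le\frac{D+1}\Lambda\qquad\text{for all }v\in I.
\end{equation}
Let $R_j$ be the value of $|V|^{-1}\sum_{v\in I}r(v)$ at that time. Apart from the moves, at most $B_2$ edges will be added to $S$ in total.

\medskip\noindent{\bf Step 3. The procedure stays within the budget.}
Let $w$ be the total weight of the moves made so far. Each move increases $w$ by at least $1$ and at most $D+1$, and
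$$\vol P\le e^{-w/\Lambda}\vol P_0,$$
where both volumes are taken in the affine hull of $P_0$.

Suppose that $w\le B_1+D+1$. Then $|S|\le B-k-1$, so by~\eqref{eq:helly} there is a point $p^*\in K^*(S)$. For every cut $g_v\le\varepsilon_j$ made so far we have $g_v(p^*)\le\varepsilon_j/2$. Since $0\le g_v\le1$ on $P_0$ and $\varepsilon_0\le\varepsilon_j$, the set $p^*+\tfrac{\varepsilon_0}2(P_0-p^*)$ satisfies all these cuts. Therefore
$$\vol P\ge(\varepsilon_0/2)^k\vol P_0,$$
and comparing the two estimates gives $w\le B_1$.

By induction on the number of moves, $w\le B_1$ at all times. So every round ends, and $P$ always has the same dimension as $P_0$.

\medskip\noindent{\bf Step 4. Lowering the prices.}
Let $j\ge1$. Apply Lemma~\ref{lem:cap} with $u=u_{j-1}$ to the set $P$ obtained at the end of round $j-1$. Extend the resulting coloring of $I$ to a coloring $\chi$ of $V$ by using a new color, white, on $V\setminus I$.

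By~\eqref{eq:end}, and since $\Lambda\ge52u_0$ and $u_0\le D$, the number of colors is at most $1+e^{D/2+u_0}\le e^{2D}$. Moreover,
\begin{equation}\label{eq:ent}
\mathsf H(\chi)\le1+u_0(R_{j-1}+1).
\end{equation}
If $v,v'\in I$ have the same color, then $|g_v-g_{v'}|\le\tau$ on $P$, where $\tau=k^{5-u_{j-1}}=\varepsilon_j/k$.

Take $W$ and $\kappa$ from Lemma~\ref{lem:pool}. Add to $S$ all edges that meet $W$, and put $\kappa_j=\kappa$. Over all rounds this adds at most $J\cdot15tD\log k\cdot D=B_2$ edges, as promised.

We check $(*)$. Given $v\in I$, choose $v'$ of the same color with exactly $\kappa(v)$ non-blocked edges, and add these edges to $S$. Let $p\in K^*(S)\subseteq P$. By~\eqref{eq:local}, $p$ vanishes on $W$. So every blocked edge contains a vertex $y\in I$ with $g_y(p)\le\tau$. Applying~\eqref{eq:local} at $v'$ gives $g_{v'}(p)\le D\tau$. Hence
$$g_v(p)\le(D+1)\tau\le\varepsilon_j/2.$$

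\medskip\noindent{\bf Step 5. The contradiction.}
By~\eqref{eq:end}, Lemma~\ref{lem:pool} and~\eqref{eq:ent},
$$R_j\le\frac{4\mathsf H(\chi)+5}\Lambda\le\frac{13u_0(R_{j-1}+1)}\Lambda=\frac\eta4(R_{j-1}+1).$$
Since $R_0\le k$, we obtain $R_J\le\eta/3+(\eta/4)^Jk\le\eta/2$.

Choose $p$ uniformly from the final set $P$. For $v\in I$, the inequality $p_v>1/k$ is equivalent to $g_v(p)>\varepsilon_J=k^{-4}$. It has probability $1-e^{-r(v)}\le r(v)$. So for some $p\in P$ it holds for at most $R_J|V|\le\eta|V|/2$ vertices of $I$. There are at most $\eta|V|/2$ white vertices. Thus at most $\eta|V|$ vertices satisfy $p_v>1/k$, contrary to Lemma~\ref{lem:spread}. \qed

\section{Deduction of Theorem~\ref{thm:lower} from Lemma~\ref{lem:removal}}

Let $s,h,M$ be as in Lemma~\ref{lem:removal}. We prove that
\begin{equation}\label{eq:s}
\delta(d,k)\ge\frac s{d+1}\qquad\text{whenever }M^h\le k<d.
\end{equation}
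Since $\log M^h=O(s^3\log(2s))$, this gives the theorem for large $k$. For bounded $k$ the theorem follows from the Rado bound.

First let $\mu$ be absolutely continuous. Put $N=d+1$ and $\lambda=N\mu$, and note that $N>k\ge2^{29}s^9$. We build a tree of height $h$ whose nodes are Borel sets. The root is $\mathbb R^d$. The children of a node $\Omega$ at level less than $h$ are the $M$ sets $\Omega\setminus R_j$ from Lemma~\ref{lem:removal}. A node at level $i$ has mass at least $N-iN/(2h)\ge N/2$, so the lemma always applies.

There are at most $M^h\le k$ nodes at levels less than $h$. Choose a $k$-flat $\alpha$ containing their points $c(\Omega)$. Suppose that a closed half-space $H\supset\alpha$ has $\lambda(H)\le s$. Descend from the root, each time removing a set $R_j$ with $\lambda(H\cap R_j)\ge2s/h$. The $h$ removed sets are pairwise disjoint, so $\lambda(H)\ge2s$, a contradiction. Hence $\depth_\mu(\alpha)\ge s/N$.

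For an arbitrary $\mu$, take absolutely continuous measures $\mu_m$ converging weakly to $\mu$, and flats $\alpha_m$ of $\mu_m$-depth at least $s/N$. By tightness, some ball has $\mu_m$-measure greater than $1-s/N$ for all $m$, and every $\alpha_m$ meets this ball. So we may assume that $\alpha_m$ converges to a flat $\alpha$. Move $\alpha_m$ to $\alpha$ by isometries tending to the identity. The moved measures still converge weakly to $\mu$, and each gives mass at least $s/N$ to every closed half-space $H\supset\alpha$. By the portmanteau theorem, $\mu(H)\ge s/N$. This proves~\eqref{eq:s}. \qed

\section{Separated caps}

We prove Lemma~\ref{lem:cap}. The idea is to push caps outwards along their normals until they become disjoint. It is a variant, for volumes of caps, of the device that Dudley~\cite{dud} and Bronshtein and Ivanov~\cite{bi} used to approximate convex bodies by polytopes.

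Put $\varepsilon=k^{-u}$ and $\ell=u-3$. If $P$ is a point, one color suffices. Otherwise, by John's theorem, we may choose coordinates in the affine hull of $P$ so that $\mathbb B\subseteq P\subseteq k\mathbb B$, where $\mathbb B$ is the unit ball. Let $b_v$ be the gradient of $g_v$. Since $0\le g_v\le1$ on $\mathbb B$, we have $|b_v|\le1$. Put $C_v=P\cap\{g_v\le\varepsilon\}$.

We construct partitions $\chi_0,\ldots,\chi_\ell$ of $I$, each refining the previous one. Every class of $\chi_i$ will have a {\it reference vector} $b$ such that $|b_v-b|\le k^{-i}$ for all $v$ in the class. The partition $\chi_0$ has one class, with $b=0$.

Let $i<\ell$, and consider a class of $\chi_i$ with reference vector $b$. Scan its elements in order of increasing $r(v)$. If $b_v$ is within distance $k^{-i-1}$ of $b_w$ for some previously selected $w$, attach $v$ to one such $w$. Otherwise select $v$. Each selected $w$, with the elements attached to it, forms a class of $\chi_{i+1}$ with reference vector $b_w$. Note that $r(w)\le r(v)$ for every $v$ in this new class.

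We claim that the selected elements of the given class of $\chi_i$ satisfy
\begin{equation}\label{eq:kraft}
\sum_{w\text{ selected}}e^{-r(w)}\le e.
\end{equation}
Consider the translates $C_w-k^{i-1}(b_w-b)$. They lie in $P+\mathbb B/k\subseteq(1+1/k)P$, whose volume is at most $e\vol P$. So it suffices to show that they are pairwise disjoint.

If the translates for $v\ne w$ meet, then $x-y=k^{i-1}(b_v-b_w)$ for some $x\in C_v$ and $y\in C_w$. Hence
$$k^{-i-3}<k^{i-1}|b_v-b_w|^2=\langle b_v-b_w,x-y\rangle=g_v(x)-g_v(y)+g_w(y)-g_w(x)\le2\varepsilon.$$
This is impossible, because $i\le u-4$. The claim is proved.

By~\eqref{eq:kraft}, each class splits into at most $\exp(\max r+1)$ classes. By~\eqref{eq:kraft} and Gibbs' inequality, the entropy of this splitting is at most $1$ plus the mean of $r$ over the class. Hence $\mathsf H(\chi_{i+1})\le\mathsf H(\chi_i)+\bar r+1$. So $\chi=\chi_\ell$ satisfies assertions 2 and 3.

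Finally, let $\chi(v)=\chi(w)$. Then $|b_v-b_w|\le2k^{-\ell}$, so $g_v-g_w$ varies by at most $4k^{1-\ell}$ on $P$. This function is at most $\varepsilon$ on $C_v$ and at least $-\varepsilon$ on $C_w$, and both sets are non-empty. Therefore
$$|g_v-g_w|\le\varepsilon+4k^{4-u}\le k^{5-u}\quad\text{on }P.\eqno\qed$$

\section{The random hypergraph}

We prove Lemma~\ref{lem:random}. Choose the bijections $\pi_{i,a}$ independently and uniformly. We show that each of the two properties fails with probability less than $\tfrac12$.

\medskip\noindent{\bf Property (A).}
Fix $1\le y\le\eta tn$. Put $\xi=y/(tn)$ and $j=\lfloor3y/(2t)\rfloor+1$, so that $j>\xi n$ and $y<2tj/3$. There are at most $(e/\xi)^y$ sets $Y$ of size $y$. There are at most $(eDn/j)^j\le(eD/\xi)^j$ ways to choose $j$ edge labels $(i,x)$. The probability that $j$ given edges all lie in a given $Y$ is at most
$$\prod_{a=1}^t\left(\frac{|Y\cap V_a|}n\right)^j\le\xi^{tj},$$
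by the inequality of arithmetic and geometric means. So the probability that some set of size $y$ contains $j$ edges is at most
$$\left(\frac{eD}\xi\,\xi^t\Bigl(\frac e\xi\Bigr)^{2t/3}\right)^j=\left(e^3D\,(e^2\xi)^{t/3-1}\right)^j\le\left(De^{6-t}\right)^j.$$
Each $j\ge1$ arises from at most $t$ values of $y$. Since $De^{6-t}\le e^6k^{-5/2}$, the sum over $y$ is less than $\tfrac12$.

\medskip\noindent{\bf Property (B).}
This is a finite form of an entropy inequality for random regular graphs, see Bowen~\cite{bow} and Backhausz and Szegedy~\cite{bs}. We give the counting argument, using the standard estimates of the method of types~\cite[Chapter 11]{ct}.

Put $q=\lfloor e^{2D}\rfloor$ and fix $a$. The maps $\sigma_1,\ldots,\sigma_D:V_a\to V_{a+1}$ are independent uniform bijections. Fix a candidate $Q$ for $\Sigma_a$. This is a distribution on $[q]^{D+1}$ whose probabilities are multiples of $1/n$ and whose last $D$ marginals all equal some $\nu$. There are at most $(n+1)^{q^{D+1}}$ candidates.

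The number $L$ of colorings of $V_{a+1}$ with distribution $\nu$ is at least $e^{n\mathsf H(\nu)}/(n+1)^q$. The number of maps $V_a\to[q]^{D+1}$ with distribution $Q$ is at most $e^{n\mathsf H(Q)}$. Given such a coloring and such a map, the probability that the map records the correct color of $\sigma_i(v)$ for all $i$ and $v$ is $L^{-D}$.

So if $\mathsf H(Q)<(D-1)\mathsf H(\nu)-1$, the probability that $\Sigma_a=Q$ for some coloring is at most
$$e^{n\mathsf H(Q)}L^{1-D}\le(n+1)^{qD}e^{-n}.$$
Since $n\ge q^{3D}$, we have $q^{D+1}+qD\le2\sqrt n$. Hence (B) fails with probability at most $t(n+1)^{2\sqrt n}e^{-n}<\tfrac12$. \qed

\section{Proofs of the Spreading Lemma and the Pool Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
The argument resembles the proof of the null space property for expander matrices~\cite{bgiks}. Write $p(Y)=\sum_{v\in Y}p_v$. Put $X=\{v:p_v>1/k\}$, and suppose that $|X|\le\eta|V|$.

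By (A), any $j$ edges contained in $X$ cover at least $2tj/3$ vertices. By Hall's theorem, the edges $f\subseteq X$ have pairwise disjoint subsets $I_f\subseteq f$ of size $2t/3$. For the other edges put $I_f=\varnothing$.

Each $v\in X$ lies in $I_f$ for at most one $f$. Apply~\eqref{eq:local} at $v$ with $S=\{f\}$ for this edge, or with $S=\varnothing$ if there is none. Summing over $v\in X$ gives
$$p(X)\le\sum_{f\in E}|(f\cap X)\setminus I_f|\cdot\min_{w\in f}p_w.$$
An edge $f\subseteq X$ contributes at most $p(I_f)/2$. Any other edge contributes at most $t\,p(f\setminus X)$. Hence
$$p(X)\le\tfrac12p(X)+tD\,p(V\setminus X).$$
It follows that $|V|=p(V)\le(2tD+1)\,p(V\setminus X)\le(2tD+1)|V|/k$. This is false, since $2tD+1<k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pool}]
We use rejection sampling with an error controlled by relative entropy, in the spirit of~\cite{hjmr}. Put $m=\lceil15\log D\rceil\le15\log k$.

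\medskip\noindent{\bf One coordinate.}
Let $Q$ and $\nu$ be distributions on a finite set with $\KL(Q\|\nu)<\infty$. We claim that independent samples $z_1,\ldots,z_m$ from $\nu$ can be coupled with a sample $y$ from $Q$ so that
\begin{equation}\label{eq:couple}
\Pr\bigl(y\notin\{z_1,\ldots,z_m\}\bigr)\le2\KL(Q\|\nu)+1/D.
\end{equation}
Let $A=\{z:Q(z)\le e^2\nu(z)\}$. In the formula
$$\KL(Q\|\nu)=\sum_z\Bigl(Q(z)\log\frac{Q(z)}{\nu(z)}-Q(z)+\nu(z)\Bigr)$$
all terms are non-negative, and a term with $z\notin A$ is at least $Q(z)$. So $Q(A^c)\le\KL(Q\|\nu)$. If $Q(A)<\tfrac12$, then~\eqref{eq:couple} is trivial.

Otherwise, accept each $z_i$ independently with probability $\mathbf 1_A(z_i)Q(z_i)/(e^2\nu(z_i))$. Each sample is accepted with probability $Q(A)/e^2\ge\tfrac1{15}$, and an accepted sample has law $Q(\cdot\mid A)$. With probability $Q(A^c)$, draw $y$ from $Q(\cdot\mid A^c)$. In the remaining case let $y$ be the first accepted sample, or a fresh sample from $Q(\cdot\mid A)$ if none is accepted. Then $y$ has law $Q$, and the probability in~\eqref{eq:couple} is at most $Q(A^c)+e^{-m/15}$. This proves the claim.

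\medskip\noindent{\bf A whole star.}
For each $a\in[t]$ and $i\in[D]$, choose $m$ independent uniform vertices of $V_{a+1}$. Let $W$ be the set of all chosen vertices, so that $|W|\le tDm$.

Fix $a$ and write $\nu=\nu_{a+1}$. For a color $\gamma$ occurring on $V_a$, let $Q_\gamma$ be the law of the last $D$ entries of the colored star, given that its first entry is $\gamma$.

Generate $(y_1,\ldots,y_D)$ with law $Q_\gamma$ one coordinate at a time. At step $i$, use~\eqref{eq:couple} to couple the conditional law of $y_i$, given $y_1,\ldots,y_{i-1}$, with the colors of the $i$th group of $m$ vertices. The groups remain independent and uniform under this coupling. By the chain rule for relative entropy, the expected number of $i$ for which the color $y_i$ does not occur in $W$ is at most $2\KL(Q_\gamma\|\nu^{\otimes D})+1$.

The tuple $(\gamma,y_1,\ldots,y_D)$ is the colored star of some vertex $v'\in V_a$. The $i$th edge at $v'$ is blocked whenever $y_i$ is non-white and occurs in $W$. Hence every vertex $v$ of color $\gamma$ satisfies
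$$\mathbb E\,\kappa(v)\le2\KL(Q_\gamma\|\nu^{\otimes D})+1+\sum_{i=1}^DQ_\gamma(y_i\text{ is white}).$$

Now average over $\gamma$ with respect to $\nu_a$. Each $\sigma_i$ is a bijection, so each $y_i$ then has law $\nu$. The last sum therefore averages to $D\nu(\text{white})$. By (B), the relative entropy averages to
$$D\,\mathsf H(\nu)-\mathsf H(\Sigma_a)+\mathsf H(\nu_a)\le\mathsf H(\nu_{a+1})+\mathsf H(\nu_a)+1.$$

Finally, average over $a$. By concavity of entropy, the mean of $\mathsf H(\nu_a)$ is at most $\mathsf H(\chi)$. The mean of $D\nu_a(\text{white})$ is at most $1$. So the expected mean of $\kappa$ over $V$ is at most $2(2\mathsf H(\chi)+1)+2$, and some choice of $W$ meets this bound.
\end{proof}

\section{Proof of Lemma~\ref{lem:removal}}

We use the following known fact, due to Tyler~\cite{tyl}. See Forster~\cite{for} for finite sets and Klartag~\cite{kla} for its use in the study of marginals. If a probability measure in $\mathbb R^N$ vanishes on all proper linear subspaces, then there is an invertible linear map $T$ such that the image of the measure under $y\mapsto Ty/|Ty|$ has second moment matrix $\mathrm{Id}/N$.

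Apply it to the normalized restriction of $\lambda$ to $\Omega$, lifted by $x\mapsto(x,1)$. Writing $\hat x=T(x,1)/|T(x,1)|$, we get
\begin{equation}\label{eq:iso}
\int_\Omega\langle u,\hat x\rangle^2\,d\lambda=\frac{\lambda(\Omega)}N\in\bigl[\tfrac12,1\bigr]\qquad\text{for every unit vector }u.
\end{equation}
For a Borel set $S\subseteq\Omega$ put $z(S)=\int_S\hat x\,d\lambda$. The last coordinate of $T^{-1}z(\Omega)$ is positive. Define $c(\Omega)\in\mathbb R^d$ by requiring that $T(c(\Omega),1)$ be a positive multiple of $z(\Omega)$.

Call a Borel set $S\subseteq\Omega$ {\it concentrated} if $\lambda(S)\le s$ and $|z(S)|\ge\tfrac14$.

\medskip\noindent{\bf Step 1. Light half-spaces give concentrated sets.}
Let $H$ be a closed half-space with $c(\Omega)\in H$ and $\lambda(H)\le s$. Write $H=\{x:\langle u,\hat x\rangle\ge0\}$ with $|u|=1$. Then $\langle u,z(\Omega)\rangle\ge0$. Since $|\langle u,\hat x\rangle|\le1$, identity~\eqref{eq:iso} gives
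$$\langle u,z(H\cap\Omega)\rangle\ge\frac12\int_\Omega|\langle u,\hat x\rangle|\,d\lambda\ge\frac12\int_\Omega\langle u,\hat x\rangle^2\,d\lambda\ge\frac14.$$
So $H\cap\Omega$ is concentrated.

\medskip\noindent{\bf Step 2. A net of linear size.}
Put $\tau=(8s)^{-2}$. Suppose that $S_1,\ldots,S_L$ are concentrated, and that the unit vectors $u_i=z(S_i)/|z(S_i)|$ satisfy $\langle u_i,u_j\rangle\le\tau$ for $i\ne j$. Let $m(x)$ be the number of sets $S_i$ containing $x$, so that $\int m\,d\lambda\le Ls$. We have
$$\Bigl|\sum_{i:\,x\in S_i}u_i\Bigr|\le\sqrt{m(x)+\tau m(x)^2}\le\sqrt{m(x)}+\frac{m(x)}{8s}.$$
By the Cauchy--Schwarz inequality,
$$\frac L4\le\sum_i\langle u_i,z(S_i)\rangle\le\int_\Omega\Bigl(\sqrt m+\frac m{8s}\Bigr)d\lambda\le\sqrt{NLs}+\frac L8.$$
Hence $L\le64sN$. Fix such a family with $L$ as large as possible.

\medskip\noindent{\bf Step 3. The sets $R_j$.}
Put $\theta=\tau/(8s)=2^{-9}s^{-3}$ and $A_i=\{x\in\Omega:\langle u_i,\hat x\rangle\ge\theta\}$. By~\eqref{eq:iso}, $\lambda(A_i)\le\theta^{-2}=2^{18}s^6$.

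Let $S$ be any concentrated set. By maximality, $\langle u_i,z(S)\rangle>\tau|z(S)|$ for some $i$. Then
$$\frac\tau4\le\int_S\langle u_i,\hat x\rangle\,d\lambda\le\lambda(S\cap A_i)+\theta s=\lambda(S\cap A_i)+\frac\tau8,$$
so $\lambda(S\cap A_i)\ge\tau/8=2s/h$.

Split $A_1,\ldots,A_L$ into groups of at most $G=\lfloor N/(2^{29}s^9)\rfloor$ sets. Since $G\ge N/(2^{30}s^9)$, at most $2^{36}s^{10}+1\le M$ groups are needed. Let $R_1,\ldots,R_M$ be the unions of the groups, with empty sets added if necessary. Then $\lambda(R_j)\le2^{18}s^6G\le N/(2h)$, which is assertion~1. Assertion~2 follows by taking $S=H\cap\Omega$. \qed

\end{document}
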